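\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\RR}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\cN}{\mathcal N}
\newcommand{\cK}{\mathcal K}
\newcommand{\cR}{\mathcal R}
\newcommand{\cG}{\mathcal G}
\newcommand{\cV}{\mathcal V}
\newcommand{\cM}{\mathcal M}
\newcommand{\cI}{\mathcal I}
\newcommand{\cD}{\mathcal D}
\newcommand{\jr}{\langle\rho\rangle}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theo]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Oscillatons with exponentially long lifetime]{Oscillatons with exponentially long lifetime for the Einstein--Klein--Gordon equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Oscillatons are self-gravitating, oscillating lumps of a real massive scalar field. Seidel and Suen found them numerically in 1991. Formal asymptotics predict that an oscillaton of small mass $M$ survives for a time $\exp(c_*/M)$, up to algebraic factors, where $c_*\approx 39.43$ is determined by the Schr\"odinger--Newton ground state. We prove that oscillatons exist and that they live at least for a time $\exp((c_*-o(1))/M)$. More precisely, we construct smooth asymptotically flat solutions of the Einstein--Klein--Gordon equations which are exactly time-periodic in a space-time region of this size. The proof treats the radius as the evolution variable and allows an exponentially small tail on a long finite interval. It applies to the free massive field and to every even analytic self-interaction.
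\end{abstract}

\maketitle

\section{Introduction}

We study the Einstein--Klein--Gordon system
\begin{equation}\label{EKG}
{\rm Ric}-\tfrac12{\rm Scal}\,g=2T,\qquad \Box_g\phi=V'(\phi),\qquad
T=d\phi\otimes d\phi-\big(\tfrac12|d\phi|_g^2+V(\phi)\big)g,
\end{equation}
for a Lorentzian metric $g$ in $3+1$ dimensions and a \emph{real} scalar field $\phi$. The potential satisfies
\begin{equation}\label{V}
V\in C^\infty(\RR)\ \text{is even and real analytic near }0,\qquad V(\phi)=\tfrac12\phi^2+O(\phi^4).
\end{equation}
The main example is $V=\frac12\phi^2$, and the axion potential $V=1-\cos\phi$ is another. Our goal is to prove that \eqref{EKG} has long-lived oscillating stars, and to bound their lifetime from below with the exponent predicted in the physics literature.

\begin{remark}
Such stars were discovered in simulations by Seidel and Suen \cite{SS91,SS94}, who named them oscillatons. They serve as models of axion stars and of the cores of scalar dark matter halos; see the review \cite{Fo19}. A real field carries no conserved charge which could hold the star together, and both the field and the metric depend on time.
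\end{remark}

We look for spherically symmetric solutions with
\begin{equation}\label{metric}
g=-BN\,dt^2+\frac BN\,dr^2+r^2d\Omega^2,\qquad m:=\frac r2\Big(1-\frac NB\Big).
\end{equation}
Here $B,N>0$ depend on $(t,r)$, and $m$ is the Misner--Sharp mass. Masses are measured in units of length. For frequencies just below the mass of the field, a multiple scaling ansatz leads to
\begin{equation}\label{app}
\phi_{\rm app}(t,r)=\eps^2S(\eps r)\cos\omega t,\qquad \omega=\sqrt{1-\eps^2},\qquad 0<\eps\ll1,
\end{equation}
where $S\in H^1(\RR^3)$ is the positive radial solution of the Schr\"odinger--Newton equation
\begin{equation}\label{SN}
-\Delta S+S=US,\qquad U=(-\Delta)^{-1}S^2 .
\end{equation}
Let $a_*>0$ be the radius of convergence of the Taylor series of $S(\rho)$ at $\rho=0$, and set
\begin{equation}\label{const}
\kappa_*=\sqrt8\,a_*,\qquad m_*=\frac12\int_0^\infty\rho^2S^2\,d\rho,\qquad c_*=2\kappa_*m_* .
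\end{equation}

The third harmonic generated by \eqref{app} lies in the continuous spectrum and has wave number close to $\sqrt8$. Its source is analytic for $|{\rm Im}\,r|<a_*/\eps$. One therefore expects radiation of amplitude $e^{-\kappa_*/\eps}$ and a lifetime $e^{2\kappa_*/\eps}$, up to powers of $\eps$.

\begin{remark}
This law was derived formally by Page \cite{Pa04} and by Fodor, Forg\'acs and Mezei \cite{FFM10}. The number $a_*$ is the position of the first singularity of $S$ on the imaginary axis, called $Q_3$ in \cite{FFM10}. The numerical values are $a_*\approx3.977$, $m_*\approx1.753$ and $c_*\approx39.43$; they are not used in our proofs. The tail was measured numerically in \cite{GFF11} and found to be nonzero, so that exactly periodic solutions of finite mass are not expected for $V=\frac12\phi^2$. The small amplitude limit was also analyzed in \cite{Ki08}.
\end{remark}

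\begin{remark}
The existence theorems for self-gravitating solitons known to us concern stationary metrics. Examples are boson stars made of a complex field \cite{BW00}, black holes with complex scalar hair \cite{CS17}, and Einstein--Dirac bound states near the Newtonian limit \cite{St10}. In these problems the time dependence is a phase rotation, and no higher harmonics appear. We are not aware of a published existence proof for the oscillatons of \cite{SS91}, even with a lifetime that is only a large power of $1/\eps$.
\end{remark}

\begin{remark}
For wave equations on the line, pulses with small tails were constructed by spatial dynamics in \cite{GS01,GS05}. Exponentially small tails on exponentially long intervals were obtained for quasilinear equations in \cite{GS08}, and the exact size of the tails of small Klein--Gordon breathers is studied in \cite{GGSZ25}. Our starting point is the work of Dohnal, Pelinovsky and Schneider \cite{DPS23} on periodic media. They handle infinitely many oscillatory modes by first making their forcing small and then solving on a long but finite interval. Finite speed of propagation converts the result into a statement on the initial-value problem. We follow this plan.
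\end{remark}

Our first result gives exactly periodic solutions in a very large ball.

\begin{theo}\label{thm1}
Assume \eqref{V} and let $0<\kappa<\kappa_*$. There are $\eps_0,C>0$ such that for every $\eps\in(0,\eps_0)$ system \eqref{EKG} has a smooth spherically symmetric solution of the form \eqref{metric} on
$$
\RR\times\{x\in\RR^3:\ r=|x|\le R\},\qquad R=e^{2\kappa/\eps},
$$
which is even and $2\pi/\omega$-periodic in $t$. For $\partial\in\{1,\partial_t,\partial_r\}$ it satisfies
\begin{equation}\label{est1}
|\partial(\phi-\phi_{\rm app})|\le C\eps^4e^{-\eps r/2}+\frac{e^{-\kappa/\eps}}{1+r},
\end{equation}
and
\begin{equation}\label{est2}
|B-1|+|N-1|\le\frac{C\eps^2}{1+\eps r},\qquad
\Big|m-\frac\eps2\int_0^{\eps r}\rho^2S^2d\rho\Big|\le C\eps^3 .
\end{equation}
\end{theo}

Our second result shows that these stars occur in asymptotically flat space-times of finite mass.

\begin{theo}\label{thm2}
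In the setting of Theorem \ref{thm1} there is $c>0$ such that the following holds for all small $\eps$. There are smooth, complete, spherically symmetric and time-symmetric initial data for \eqref{EKG} on $\RR^3$, which for $r\ge R$ are vacuum Schwarzschild data of mass
$$
M=m_*\eps+O(\eps^3).
$$
Their maximal globally hyperbolic development contains an isometric copy of the periodic solution $(g,\phi)$ of Theorem \ref{thm1} restricted to
$$
\cD=\{r+2|t|<R/2\}.
$$
Moreover, $|m(t,r)-M|\le e^{-c/\eps}$ at all points of $\cD$ with $r\ge\eps^{-2}$.
\end{theo}

\begin{remark}
For $|t|\le R/8$ the star thus oscillates exactly periodically and contains all but an exponentially small part of the total mass. Since $\kappa<\kappa_*$ is arbitrary, for every $\delta>0$ and all small $\eps$ we obtain an oscillaton with
$$
\text{lifetime}\ \ge\ \exp\big((c_*-\delta)/M\big).
$$
This is the law of \cite{Pa04,FFM10} as a lower bound, with the predicted constant. We do not prove the matching upper bound, and we make no claim about stability.
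\end{remark}

The proof has two steps, as in \cite{DPS23}, but each needs a different tool. In the first step we find an approximate solution with residual $\alpha\approx e^{-\kappa_*/\eps}$. Finitely many normal form transformations would only give a power of $\eps$. We instead cut off the Green function of the $k$-th harmonic at distance $1/|k|$ by an error function. This gains two time derivatives, which the quasilinear structure requires, and it produces an error with the optimal exponent.

In the second step we correct the approximate solution. The first harmonic solves a boundary value problem, and all other harmonics are integrated outwards from the center. The loss of a derivative is absorbed by a shrinking radius of analyticity in time, in the spirit of the Cauchy--Kovalevskaya theorem \cite{Ni72}. If time is normalized at the center, the lapse has an oscillation of size $\alpha$ in the far field, and this argument stops at $r\approx\alpha^{-1}$. If time is normalized in the far field, the outward integration is lost. We reach $r\approx\alpha^{-2}$ by normalizing the harmonics $|k|\lesssim1/\eps$ of the lapse in the far field and the remaining ones at the center.

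\medskip
{\bf Organization of the paper.} Section \ref{sec2} contains the equations, the function spaces and the properties of $S$. The approximate solution is built in Section \ref{sec3} and corrected in Section \ref{sec4}. Theorems \ref{thm1} and \ref{thm2} are deduced in Sections \ref{sec5} and \ref{sec6}.

\section{Spatial dynamics formulation}\label{sec2}

For the metric \eqref{metric}, the $tt$ and $rr$ components of the Einstein equations and the Klein--Gordon equation are equivalent to
\begin{equation}\label{sys}
\begin{gathered}
B_r=rB\big(N^{-2}\phi_t^2+\phi_r^2\big),\qquad (rN)_r=B\big(1-2r^2V(\phi)\big),\\
(\phi_t/N)_t-r^{-2}(r^2N\phi_r)_r+BV'(\phi)=0 .
\end{gathered}
\end{equation}

\begin{lemma}\label{bianchi}
A solution of \eqref{sys} for which $(g,\phi)$ is smooth at $r=0$ solves \eqref{EKG}. In particular, $m_t=r^2(N/B)\phi_t\phi_r$.
\end{lemma}

\begin{proof}
The tensor $Z={\rm Ric}-\frac12{\rm Scal}\,g-2T$ is divergence free, and $Z^t_t=Z^r_r=0$. The $t$ component of its divergence gives $\partial_r(r^2BZ^r_t)=0$. Hence $Z^r_t=0$ by regularity at the center, which is the formula for $m_t$. The $r$ component then shows that the angular part of $Z$ vanishes.
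\end{proof}

We introduce
$$
\tau=\omega t,\quad \rho=\eps r,\quad \phi=\eps^2u,\quad p=\eps u_\rho,\quad B=1+\eps^2b,\quad N=1+\eps^2\nu,
$$
and write $n=1/N$, $d=b-\nu$, $\Delta=\partial_\rho^2+2\rho^{-1}\partial_\rho$. We define $W$ and $F$ by
$$
2V(\eps^2u)=\eps^4W(u),\qquad V'(\eps^2u)=\eps^2u\big(1+\eps^4F(u)\big).
$$
They are analytic in $(\eps,u)$, with $W=u^2+O(\eps^4u^4)$ and $F=O(u^2)$. Let
$$
Jf=\int_\rho^\infty sf(s)\,ds,\qquad Kf=\frac1\rho\int_0^\rho s^2f(s)\,ds,
$$
so that $J+K=(-\Delta)^{-1}$ on radial functions. System \eqref{sys} follows from
\begin{gather}
b_\rho=\rho E,\qquad d=KH,\qquad E:=B(\omega^2n^2u_\tau^2+p^2),\qquad H:=E+BW(u),\label{grav}\\
\eps^2\Delta u-\omega^2u_{\tau\tau}-u=\eps^2\cN,\qquad \cN:=c_1u_{\tau\tau}+c_2u_\tau+c_3u+c_4p,\label{KG}
\end{gather}
where
\begin{equation}\label{coef}
\begin{aligned}
c_1&=-\omega^2n^2(1+N)\nu, & c_2&=-\omega^2n^3\nu_\tau,\\
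c_3&=nd+\eps^2nBF(u), & c_4&=-\eps n\big(\rho^{-1}d-\rho BW(u)\big).
\end{aligned}
\end{equation}
The last bracket equals $\nu_\rho$. The value $b(\tau,0)$ is free; it fixes the time coordinate.

We expand in Fourier series $f=\sum_kf_k(\rho)e^{ik\tau}$. Throughout, $u$, $p$ and $\cN$ contain only the functions $\cos k\tau$ with odd $k$, while $b,\nu,E,H$ contain only those with even $k$. All coefficients are real for real $\rho$. They are even in $\rho$, except that $p$ is odd. Our maps preserve these symmetries. We write
$$
[f]=2f_1,\qquad Pf=[f]\cos\tau,\qquad Q=1-P .
$$
Equation \eqref{KG} then reads
\begin{equation}\label{modes}
(\Delta-1)[u]=[\cN],\qquad (\eps^2\Delta+\lambda_k^2)u_k=\eps^2\cN_k\quad(|k|\ge3),\qquad \lambda_k=\sqrt{\omega^2k^2-1}.
\end{equation}
With $\rho$ as evolution variable, the first harmonic is hyperbolic and all the others are oscillatory.

\subsection{Function spaces}
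Put $\jr=1+|\rho|$ and
$$
w_0(\rho)=e^{-|{\rm Re}\,\rho|/2},\qquad w_1(\rho)=\jr^{-1}.
$$
Let $D$ be an interval starting at $0$ or a strip $\Sigma_a=\{|{\rm Im}\,\rho|<a\}$. The coefficients $f_k$ are continuous in the first case and holomorphic in the second. Given $\sigma:D\to[1,3]$ and a positive profile $w$ on $D$, we define Banach spaces by
$$
\|f\|_{X(w)}=\sum_k\sup_D\frac{e^{\sigma|k|}|f_k|}{w},\qquad
\|f\|_{Y(w)}=\sum_k\frac1{1+|k|}\sup_D\frac{e^{\sigma|k|}|f_k|}{w}.
$$
The notation $f=O_X(w)$ means $\|f\|_{X(w)}\le C$ with $C$ independent of $\eps$, and likewise for $O_Y$.

\begin{lemma}\label{prod}
We have $\|f_\tau\|_{Y(w)}\le\|f\|_{X(w)}$ and
$$
\|fg\|_{X(ww')}\le\|f\|_{X(w)}\|g\|_{X(w')},\qquad \|fg\|_{Y(ww')}\le\|f\|_{X(w)}\|g\|_{Y(w')}.
$$
\end{lemma}

\begin{proof}
Only the last bound is not immediate. Let $k=j+l$ and $z=|j|+|l|-|k|\ge0$. Then $1+|l|\le(1+|k|)(1+z)\le(1+|k|)e^{\sigma z}$, and we sum over $j$ and $l$.
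\end{proof}

In particular $X(1)$ is a Banach algebra, so $n$, $W$ and $F$ are defined by their power series for small $\eps$. On a strip we take $\sigma$ constant, and on an interval we take it nonincreasing. In both cases integration from $0$ to $\rho$ acts only on the profile. We shall use the implications
\begin{equation}\label{Kest}
\begin{aligned}
f=O_X(w_0)\ &\Longrightarrow\ Kf=O_X(w_1),\quad \rho^{-1}Kf=O_X(w_1^2),\\
f=O_X(w_1^2)\ &\Longrightarrow\ Kf=O_X(1),\quad\ \ \rho^{-1}Kf=O_X(w_1).
\end{aligned}
\end{equation}
On a strip, if $f=O_X(w_0^2)$ is even in $\rho$, then $Jf$ is even and $Jf=O_X(w_0)$. We also use the following \emph{division rule}. If $f$ is holomorphic on $\Sigma_a$, $f(0)=0$ and $|f|\le\jr w$ with $w\in\{1,w_0\}$, then $|f/\rho|\le Cw$. This is the maximum principle on a disc around $0$.

\subsection{Formal reduction}
Setting $\eps=0$, $p=0$ and $b=-JE$ in \eqref{grav}--\eqref{coef} gives the cubic map
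\begin{equation}\label{N0}
\cN^0(u)=-2\nu u_{\tau\tau}-\nu_\tau u_\tau+du,\qquad d=K(u_\tau^2+u^2),\quad \nu=-J(u_\tau^2)-d .
\end{equation}
Since $4\sin^2\tau\cos\tau=\cos\tau-\cos3\tau$, we find
\begin{equation}\label{N0h}
\cN^0(h\cos\tau)=-h\,(J+K)(h^2)\cos\tau+h\,J(h^2)\cos3\tau .
\end{equation}
The first equation in \eqref{modes} therefore reduces to \eqref{SN}. The leading order solution is
\begin{equation}\label{lead}
u^0=S\cos\tau,\qquad b^0=-J(S^2)\sin^2\tau,\qquad d^0=U-J(S^2),\qquad \nu^0=-U+J(S^2)\cos^2\tau .
\end{equation}
Differentiating \eqref{N0h} gives
\begin{equation}\label{DN0}
\big[D\cN^0(u^0)(h\cos\tau)\big]=-\cK h,\qquad \cK h:=Uh+2S\,(J+K)(Sh).
\end{equation}

\subsection{Linearized problem}
We rely on two published results.
\begin{itemize}
\item Lieb \cite{Li77}: up to translations and constant phase factors, $S$ is the only minimizer of $\|\nabla f\|_2^2-\frac12\langle|f|^2,(-\Delta)^{-1}|f|^2\rangle$ under the constraint $\|f\|_2=\|S\|_2$.
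\item Lenzmann \cite[Proposition 2]{Le09}: the operator $L:=1-\Delta-\cK$ with domain $H^2(\RR^3)$ has no nonzero radial function in its kernel.
\end{itemize}
The pair $(S,U)$ is real analytic, because it solves an analytic elliptic system; hence $a_*>0$. We have $0<U\le Cw_1$ and $U'=-\rho^{-1}K(S^2)\le0$ for $\rho\ge0$. Since $U\to0$, the comparison principle shows that $S$ and its derivatives are $O(e^{-4\rho/5})$.

\begin{lemma}\label{strip}
For every $a<a_*$, the functions $S$ and $U$ extend holomorphically to $\Sigma_a$. There $U=O(w_1)$, and $S$ and each of its derivatives are $O(w_0)$.
\end{lemma}

\begin{proof}
We use a rearrangement in Fourier space, cf.\ \cite{LS21}. Let $f$ be the real radial function with Fourier transform $|\hat S|$. It has the same $L^2$ and $H^1$ norms as $S$, and $\widehat{f^2}\ge|\widehat{S^2}|$ pointwise. So $f$ is a minimizer too. As $f$ is radial and $f(0)>0$, we get $f=S$, that is, $\hat S\ge0$.

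Thus $S(\rho)=\int\cos(\rho\xi_1)\,d\mu(\xi)$ with a positive measure $\mu$, and $|S^{(2j)}(0)|=\int\xi_1^{2j}d\mu$. It follows that $\int\cosh(a\xi_1)\,d\mu<\infty$ for $a<a_*$. Hence $S$ is bounded and holomorphic on $\Sigma_a$.

Integrating $(\rho U)''=-\rho S^2$ along vertical segments and using the division rule shows that $U$ is bounded and holomorphic on $\Sigma_a$. Gronwall's inequality for $(\rho S)''=(1-U)\rho S$ along the same segments carries the decay of $S$ from $\RR$ to $\Sigma_a$. The derivatives are bounded by Cauchy's estimate in a slightly wider strip, and $U=(J+K)S^2=O(w_1)$.
\end{proof}

\begin{lemma}\label{Linv}
The equation $Lh=f$ has a linear solution operator $L^{-1}$ with the following properties.
\begin{itemize}
\item[(a)] If $f$ is continuous on $[0,\infty)$ and $|f|\le w$ with $w\in\{w_0,w_1\}$, then $h\in C^2$, $h'(0)=0$ and $|h|+|h'|\le Cw$.
\item[(b)] If $f$ is even and holomorphic on $\Sigma_a$, $a<a_*$, and $|f|\le w_0$, then $h$ is even and holomorphic, and $|h|+|h'|\le Cw_0$ on $\Sigma_a$.
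\end{itemize}
\end{lemma}

\begin{proof}
(a) Let $C_w$ be the space of continuous radial functions which are $O(w)$. The operator $(1-\Delta)^{-1}$ is convolution with $e^{-|x|}/(4\pi|x|)$. So it and its gradient are bounded on $C_w$ and on $C_{ww_1}$. Since $\cK$ maps $C_w$ into $C_{ww_1}$, the operator $(1-\Delta)^{-1}\cK$ is compact on $C_w$. A fixed vector of it is $O(w_1^2)$. It therefore lies in $H^2(\RR^3)$ and vanishes by Lenzmann's theorem. The Fredholm alternative gives (a).

(b) Take the solution from (a), extended evenly, and put $\psi=\rho h$, $\chi=\rho(J+K)(Sh)$. Then
$$
\psi''=(1-U)\psi-2S\chi-\rho f,\qquad \chi''=-S\psi .
$$
This linear system has holomorphic coefficients, so $\psi$ and $\chi$ extend to $\Sigma_a$. On the vertical segment over $x\in\RR$, use the unknowns $(\psi,\psi')/(\langle x\rangle w_0(x))$ and $(\chi,\chi')$. Their values at $x$, the coefficients and the source are all bounded uniformly in $x$. Gronwall's inequality gives $|\psi|+|\psi'|\le C\jr w_0$. Now apply the division rule to $h=\psi/\rho$ and $h'=(\psi'-h)/\rho$.
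\end{proof}

\section{Construction of the approximate solution}\label{sec3}

For the rest of the paper we fix $a$ and $a'$ with $\kappa/\sqrt8<a<a'<a_*$ and set
$$
\alpha=e^{-\sqrt8\,a/\eps}.
$$

\begin{theo}\label{approx}
For small $\eps$ there are $u^*,b^*,\nu^*$ which satisfy \eqref{grav} and
$$
\eps^2\Delta u^*-\omega^2u^*_{\tau\tau}-u^*=\eps^2(\cN^*+\cR),
$$
where $\cN^*$ is $\cN$ evaluated at $(u^*,b^*,\nu^*)$. With $D=[0,\infty)$ and $\sigma\equiv3$ we have
\begin{gather*}
(u^*-u^0)_\tau,\ \eps(u^*-u^0)_\rho=O_X(\eps^2w_0),\qquad b^*-b^0,\ \nu^*-\nu^0=O_X(\eps^2w_1),\\
P\cR=0,\qquad \cR=O_Y(\alpha w_0).
\end{gather*}
\end{theo}

\subsection{An approximate inverse for the higher harmonics}
For $|k|\ge3$ let $\mu_k=\lambda_k/\eps$ and $\vartheta_k(s)={\rm erf}(|k|s)$. Define the even kernels
$$
G_k(s)=\frac{\sin\mu_ks}{2\mu_k}\big({\rm sgn}\,s-\vartheta_k(s)\big),\qquad
r_k(s)=\vartheta_k'(s)\cos\mu_ks+\frac{\vartheta_k''(s)}{2\mu_k}\sin\mu_ks .
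$$
They satisfy $G_k''+\mu_k^2G_k=\delta_0-r_k$. For $f$ even and holomorphic on $\Sigma_{a'}$ we put
$$
\cG_kf=\rho^{-1}\,G_k*(\rho f),
$$
with convolution along horizontal lines. Then $\cG_kf$ is even and holomorphic, and
\begin{equation}\label{Gid}
(\eps^2\Delta+\lambda_k^2)\,\cG_kf=\eps^2\big(f-\rho^{-1}r_k*(\rho f)\big).
\end{equation}

\begin{lemma}\label{green}
Let $|f|\le w_0$ on $\Sigma_{a'}$. Then, uniformly in $|k|\ge3$,
\begin{align}
|k||\cG_kf|+\eps|(\cG_kf)'|&\le C\eps|k|^{-1}w_0&&\text{on }\Sigma_{a'},\label{G1}\\
|\rho^{-1}r_k*(\rho f)|&\le C\alpha w_0&&\text{on }\RR.\label{G2}
\end{align}
For $f=SJ(S^2)$ and $|k|=3$, the right-hand side of \eqref{G1} can be replaced by $C\eps^2w_0$.
\end{lemma}

\begin{proof}
Let $g=\rho f$. For real $s$ we have $|g(\rho-s)|\le\langle s\rangle e^{|s|/2}\jr w_0(\rho)$ and
$$
|G_k|\le C\eps|k|^{-1}e^{-k^2s^2},\qquad |G_k'|\le Ce^{-k^2s^2},\qquad |r_k|\le C|k|(1+|ks|)e^{-k^2s^2}.
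$$
Hence $|G_k*g|\le C\eps k^{-2}\jr w_0$ and $|G_k'*g|\le C|k|^{-1}\jr w_0$. The division rule gives \eqref{G1}.

For \eqref{G2} write
$$
r_k=\sum_\pm e^{\pm i\mu_ks}\Big(\frac{\vartheta_k'}2\mp\frac{i\vartheta_k''}{4\mu_k}\Big),
$$
and move the integration in $r_k*g$ to the line ${\rm Im}\,s=\pm3a/|k|$. On this line $|e^{-k^2s^2}|=e^{9a^2}e^{-k^2({\rm Re}\,s)^2}$, so the bracket has bounded integral against $\langle s\rangle e^{|s|/2}$. Since $\lambda_k/|k|$ increases with $|k|$, the exponential has modulus
$$
e^{-3a\mu_k/|k|}\le e^{-a\lambda_3/\eps}\le C\alpha .
$$
Thus $|r_k*g|\le C\alpha\jr w_0$ on $\RR$, which proves \eqref{G2} for $|\rho|\ge1$. By Cauchy's estimate the same argument applies to $g'$. As $r_k*g$ is odd, \eqref{G2} follows for $|\rho|\le1$ as well.

For $f=SJ(S^2)$, the derivatives of $g$ up to order three are $O(\jr w_0)$ on $\Sigma_{a'}$ by Lemma \ref{strip}. The last claim follows from $\mu_3^2\,G_3*g=g-r_3*g-G_3*g''$ and the same identity for $g'$.
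\end{proof}

\subsection{Proof of Theorem \ref{approx}}
We work with $D=\Sigma_{a'}$, $\sigma\equiv3$, the normalization $b=-JE$, and the norm
$$
\|u\|=\|u_\tau\|_{X(w_0)}+\|\eps u_\rho\|_{X(w_0)} .
$$

Regard $p$ for a moment as an independent variable, and let $u_\tau$ and $p$ range over a bounded set in $X(w_0)$. The quantities $E,H\in X(w_0^2)$ depend on $(b,\nu)$ only through $(\eps^2b,\eps^2\nu)$. So for small $\eps$ the equations $b=-JE$, $\nu=b-KH$ are solved by contraction in a ball of $X(w_1)^2$. By Lemma \ref{prod} and \eqref{Kest}, the solution $(b,\nu)$ and the function $\cN\in Y(w_0)$ depend analytically on $(u,p,\eps)$, with uniformly bounded derivatives. They are invariant under $(p,\eps)\mapsto(-p,-\eps)$, and they reduce to \eqref{N0} at $(p,\eps)=(0,0)$.

Now set $p=\eps u_\rho$ again. For $\|u-u^0\|\le\eps$ we have $p=O_X(\eps w_0)$, and therefore
\begin{equation}\label{Nclose}
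\cN(u^0)=\cN^0(u^0)+O_Y(\eps^2w_0),\qquad D\cN(u)v=D\cN^0(u^0)v+O_Y(\eps\|v\|w_0).
\end{equation}

Write $h=[u]-S$, let $\cG$ act as $\cG_k$ on the $k$-th harmonic, and define
$$
\Psi(u)=u^0-L^{-1}\big([\cN(u)]+US+\cK h\big)\cos\tau+\cG Q\cN(u).
$$
By \eqref{N0h}, \eqref{Nclose} and Lemmas \ref{Linv} and \ref{green}, we have $\|\Psi(u^0)-u^0\|\le C\eps^2$. Using also \eqref{DN0}, we get for $\|u-u^0\|\le\eps$
$$
\|PD\Psi(u)v\|\le C\|Qv\|+C\eps\|v\|,\qquad \|QD\Psi(u)v\|\le C\eps\|v\| .
$$
Fix a small $\theta>0$ and use the equivalent norm $\theta\|Pv\|+\|Qv\|$. For small $\eps$, the map $\Psi$ is then a contraction of the ball of radius $\theta\eps$ around $u^0$. Its fixed point satisfies $\|u^*-u^0\|\le C\eps^2$, and the bounds on $b^*$ and $\nu^*$ follow.

The fixed point equation gives $Lh=-[\cN^*]-US-\cK h$, which by \eqref{SN} is the first equation in \eqref{modes}. For $|k|\ge3$, formula \eqref{Gid} gives $\cR_k=-\rho^{-1}r_k*(\rho\cN^*_k)$. Hence $\cR=O_Y(\alpha w_0)$ on the real axis by \eqref{G2}. \hfill$\Box$

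\section{Construction of the exact solution on a long interval}\label{sec4}

We now work on $D=[0,\ell]$ with the parameters
$$
\ell=e^{2\kappa/\eps},\qquad \ell_1=\eps^{-2},\qquad \eta=\alpha/\eps,\qquad k_0=\sqrt8\,a/\eps .
$$
Since $\kappa<\sqrt8\,a$, both $\eta$ and $\eta^2\ell$ are exponentially small. We need the profiles
$$
w=w_0+\eta w_1,\qquad w_2=w_1^2+\eps w_1+\ell^{-1}.
$$
On $D$ they satisfy
\begin{equation}\label{prof}
w+w_2\le Cw_1,\qquad w_0\le Cw_1w_2,\qquad \int_0^\ell w_2\,ds+\int_0^\ell s\,ww_1\,ds\le C .
\end{equation}
For a large constant $\Lambda\ge1$, to be chosen at the end, we set
$$
\sigma(\rho)=3-\Lambda\eps\int_0^\rho w_2\,ds-\min\{1,(\rho/\ell_1-1)_+\}.
$$
In this section $C$ and the symbols $O_X,O_Y$ are independent of $\Lambda$, while $C_\Lambda$ may depend on $\Lambda$. We take $\eps$ small depending on $\Lambda$. Then $\sigma$ is nonincreasing with values in $[1,3]$, and the bounds of Theorem \ref{approx} remain valid.

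We look for $u=u^*+v$ with $v=h\cos\tau+Qv$. The function $h$ is defined on $[0,\infty)$ and $Qv$ on $[0,\ell]$. All coefficients are $C^1$ with vanishing derivative at $0$, and the norm is
$$
\|v\|=\sup_{\rho\ge0}\frac{|h|+\eps|h'|}{w_1}+\|(Qv)_\tau\|_{X(w_1)}+\|\eps(Qv)_\rho\|_{X(w_1)} .
$$
If $\|v\|\le\eta$, then $u,u_\tau,p=O_X(w)$.

\subsection{The metric and the choice of time}
Let $\Pi$ be the projection onto the harmonics $|k|\le k_0$, and let $E^*$ be the value of $E$ at the approximate solution. We solve \eqref{grav} in the form
\begin{equation}\label{gauge}
b=b^*+\cI(E-E^*),\qquad \nu=b-KH,\qquad \cI f:=\int_0^\rho sf\,ds-\Pi\int_0^{\ell_1}sf\,ds .
\end{equation}
A dot will denote the derivative with respect to $v$, at a point with $\|v\|\le\eta$ and in a direction $\dot v$ with $\|\dot v\|\le1$.

\begin{lemma}\label{met}
For $\|v\|\le\eta$, system \eqref{gauge} has a unique solution $(b,\nu)$ in the unit ball of $X(1)^2$ around $(b^*,\nu^*)$. It depends smoothly on $v$, and
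\begin{itemize}
\item[(a)] $\dot d=O_X(w_1+\eta)$ and $\rho^{-1}\dot d=O_X(w_1)$;
\item[(b)] $\dot b=-\Gamma(\tau)+O_X(1)$, where $\|\Gamma\|_{X(1)}\le C_\Lambda$ and $|\Gamma_k|\le C$ for all $k$;
\item[(c)] $\eta\dot b,\ \eta\dot d,\ \eta\dot\nu=O_X(\eps w_2)$.
\end{itemize}
\end{lemma}

\begin{proof}
By \eqref{Kest} and \eqref{prof}, the operators $K$ and $f\mapsto\int_0^\rho sf\,ds$ map $X(ww_1)$ to $X(1)$ with norm at most $C$. For $s\le\ell_1$ and $|k|\le k_0$ we have $(3-\sigma(s))|k|\le C\Lambda$. Hence $\cI:X(ww_1)\to X(1)$ has norm at most $C_\Lambda$.

A variation of $(b,\nu)$ of size one in $X(1)^2$ changes $E$ and $H$ by $O_X(\eps^2w^2)$. So \eqref{gauge} is a fixed point equation with Lipschitz constant $C_\Lambda\eps^2$, and the center of the ball is moved by at most $C_\Lambda\eta$. This gives existence, uniqueness and smoothness. Differentiating, we obtain first $\dot b,\dot\nu=O_X(C_\Lambda)$ and then, since $C_\Lambda\eps^2\le1$,
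$$
\dot E,\ \dot H=O_X(ww_1)=O_X(w_0w_1+\eta w_1^2).
$$
Now (a) follows from \eqref{Kest}, and (b) holds with $\Gamma=\Pi\int_0^{\ell_1}s\dot E\,ds$.

For $\dot d$, claim (c) follows from (a). Since $\dot\nu=\dot b-\dot d$, it remains to treat $\dot b$. For $\rho\le2\ell_1$ we use (b) and $\eta C_\Lambda\le\eps w_1^2$. For $\rho\ge2\ell_1$ we write
$$
\dot b=(1-\Pi)\int_0^{\ell_1}s\dot E\,ds+\int_{\ell_1}^\rho s\dot E\,ds .
$$
In the first term $\sigma(\rho)\le\sigma(s)-1$ and $|k|>k_0$, so we gain a factor $e^{-k_0}=\alpha$. The second term is $O_X(w_0(\ell_1)+\eta\log\ell)$. Thus $\dot b=O_X(\eta/\eps)$ in this region, and $\eta^2/\eps\le\eps/\ell\le\eps w_2$.
\end{proof}

\subsection{The nonlinear terms}
With this metric, $\cN$ is a smooth function of $v$, which equals $\cN^*$ at $v=0$. Its long-range linear part is the Newtonian term
$$
\cM v=U(2v_{\tau\tau}+v).
$$

\begin{lemma}\label{nonl}
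Let $\gamma=-2\Gamma\cos\tau-\Gamma_\tau\sin\tau$, with $\Gamma$ from Lemma \ref{met}. Then $\|\gamma\|_{Y(1)}\le C_\Lambda$ and
\begin{equation}\label{n1}
\dot\cN=\cM\dot v+S(\rho)\gamma(\tau)+O_Y(w_1w_2),\qquad |[\dot\cN]|\le Cw_1 .
\end{equation}
If $\dot v=\dot h\cos\tau$, then
\begin{equation}\label{n2}
\big|[\dot\cN]+\cK\dot h\big|\le C_\Lambda\eps w_1 .
\end{equation}
\end{lemma}

\begin{proof}
Integrate Lemma \ref{met}(c) along the segment from $0$ to $v$ and use Theorem \ref{approx}. This gives
\begin{equation}\label{bnu}
b-b^0,\quad \nu-\nu^0,\quad d-d^0=O_X(\eps w_2).
\end{equation}
Since $H,W=O_X(w^2)$, we also have $\rho^{-1}d,\ \rho W,\ F=O_X(w_2)$. Hence \eqref{coef} yields
\begin{equation}\label{c}
c_1+2\nu^0,\quad c_3-d^0,\quad c_4=O_X(\eps w_2),\qquad c_2+\nu^0_\tau=O_Y(\eps w_2).
\end{equation}

Next we differentiate \eqref{coef}. Using Lemma \ref{met}(a) and $\dot W,\dot F=O_X(ww_1)$, we get
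\begin{align*}
\dot c_1&=-2\dot\nu+O_X(\eps^2)\dot\nu,\\
\dot c_2&=-\dot\nu_\tau+O_X(\eps^2)\dot\nu_\tau+O_Y(\eps^2)\dot\nu,\\
\dot c_3&=\dot d+O_X(\eps^2)\dot b+O_X(\eps^2)\dot\nu+O_X(\eps^2w_1),\\
\dot c_4&=O_X(\eps^3)\dot b+O_X(\eps^3)\dot\nu+O_X(\eps w_1).
\end{align*}

The derivative $\dot\cN$ consists of three groups of terms.
\begin{itemize}
\item The $c_j$ act on $\dot v$. These terms are controlled by \eqref{c}.
\item The $\dot c_j$ act on $v$. By Lemma \ref{met}(c), $\eta\dot c_j=O_X(\eps w_2)$ for $j\ne2$ and $\eta\dot c_2=O_Y(\eps w_2)$. So these terms are $O_Y(\eps w_1w_2)$.
\item The $\dot c_j$ act on $u^*$. Here $u_\tau^*=u^0_\tau+O_X(\eps^2w_0)$ and $\eps u^*_\rho=O_X(\eps w_0)$. Keeping only $u^0$ and the leading terms of $\dot c_1,\dot c_2,\dot c_3$ causes an error $O_Y(C_\Lambda\eps^2w_0)$.
\end{itemize}
In every product at most one factor is measured in $Y$, so Lemma \ref{prod} applies. With \eqref{prof} we arrive at
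\begin{equation}\label{star}
\dot\cN=-2\nu^0\dot v_{\tau\tau}-\nu^0_\tau\dot v_\tau+d^0\dot v-2\dot\nu u^0_{\tau\tau}-\dot\nu_\tau u^0_\tau+\dot d\,u^0+O_Y(\eps w_1w_2).
\end{equation}

By \eqref{lead}, $\nu^0+U$ and $d^0-U$ are $O_X(w_0)$. By Lemma \ref{met}, $\dot\nu=-\Gamma+O_X(1)$ and $\dot d=O_X(1)$. Inserting this into \eqref{star} gives the first claim in \eqref{n1}. The second follows because $[\gamma]$ involves only $\Gamma_0$ and $\Gamma_{\pm2}$.

Now let $\dot v=\dot h\cos\tau$. Up to errors $O_X(\eps w_0w_1+\eta w_1^2)$ we have $\dot E=2S\dot h\sin^2\tau$ and $\dot H=2S\dot h$. The main term of $\dot E$ is fixed by $\Pi$, and $\int_{\ell_1}^\infty sS|\dot h|\,ds\le\eps$. Therefore
$$
\dot b=-J(2S\dot h)\sin^2\tau+O_X(C_\Lambda\eps),\qquad \dot d=K(2S\dot h)+O_X(\eps).
$$
The main terms are the linearizations of the metric functions in \eqref{N0}. So \eqref{star} becomes $\dot\cN=D\cN^0(u^0)\dot v+O_Y(C_\Lambda\eps w_1)$, and \eqref{n2} follows from \eqref{DN0}.
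\end{proof}

\subsection{Outward integration of the higher harmonics}
For $|k|\ge3$ let
$$
q_k(\rho)=\lambda_k^2+\eps^2(2k^2-1)U(\rho).
$$
Then $k^2/2\le q_k\le2k^2$ and $q_k'\le0$. For $f=Qf$ we define $y=\cV f$ by
\begin{equation}\label{volt}
\eps^2\Delta y_k+q_ky_k=\eps^2f_k,\qquad y_k(0)=y_k'(0)=0 .
\end{equation}

\begin{lemma}\label{out}
For $f=Qf$, and for $\gamma=Q\gamma$ independent of $\rho$,
$$
\|\cV f\|\le C\Lambda^{-1}\|f\|_{Y(w_1w_2)},\qquad \|\cV(S\gamma)\|\le C\eps^2\|\gamma\|_{Y(1)} .
$$
\end{lemma}

\begin{proof}
Let $y_k$ solve the equation in \eqref{volt} with $y_k'(0)=0$ and arbitrary $y_k(0)$. Put $\psi=\rho y_k$ and
$$
I_0=\eps^2(y_k')^2+q_ky_k^2,\qquad I_1=\eps^2(\psi')^2+q_k\psi^2 .
$$
Since $q_k'\le0$, and since the term $2\rho^{-1}y_k'$ acts as a damping, we have $I_0'\le2\eps|f_k|\sqrt{I_0}$ and $I_1'\le2\eps\rho|f_k|\sqrt{I_1}$. Together with $\rho y_k'=\psi'-y_k$ this gives
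\begin{equation}\label{energy}
\jr\big(|k||y_k|+\eps|y_k'|\big)\le C|k||y_k(0)|+C\eps\int_0^\rho\langle s\rangle|f_k(s)|\,ds .
\end{equation}
Because $-\sigma'\ge\Lambda\eps w_2$, we have
$$
\eps\int_0^\rho w_2(s)e^{-\sigma(s)|k|}ds\le\frac{e^{-\sigma(\rho)|k|}}{\Lambda|k|}.
$$
Inserting this into \eqref{energy} and summing over $k$ proves the first bound.

For $f_k=S\gamma_k$ we subtract $z=\eps^2\gamma_kS/q_k$. The function $y_k-z$ solves the same equation with source $-\Delta z$ in place of $f_k$, and its value at $0$ is $-z(0)$. Moreover $|z|+|z'|+|\Delta z|\le C\eps^2k^{-2}|\gamma_k|w_0$. So \eqref{energy} gives $\jr(|k||y_k|+\eps|y_k'|)\le C\eps^2|\gamma_k|/|k|$, which is the second bound.
\end{proof}

\subsection{The fixed point argument}

\begin{theo}\label{exact}
There is $\Lambda$ such that, for all small $\eps$, system \eqref{grav}--\eqref{KG} has a solution $u=u^*+v$ on $[0,\ell]$ with $\|v\|\le C\alpha$. Its metric functions satisfy \eqref{bnu}.
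\end{theo}

\begin{proof}
Let $f(v)=\cN-\cN^*-\cR$. Since $(\cM v)_k=-(2k^2-1)Uv_k$, equations \eqref{modes} for $u^*+v$ are equivalent to
$$
Lh=-[f(v)]-\cK h,\qquad \eps^2\Delta v_k+q_kv_k=\eps^2\big(f(v)-\cM v\big)_k\quad(|k|\ge3)
$$
on $[0,\ell]$. Let $\mathcal E$ restrict a function to $[0,\ell]$ and continue it to $[\ell,\infty)$ as a constant multiple of $w_1$. It suffices to find a fixed point of
$$
\Phi(v)=-L^{-1}\mathcal E\big([f(v)]+\cK h\big)\cos\tau+\cV Q\big(f(v)-\cM v\big).
$$
We have $\Phi(0)=-\cV\cR$, so $\|\Phi(0)\|\le C\alpha$. For $\|v\|\le\eta$, Lemmas \ref{Linv}(a), \ref{nonl} and \ref{out} give
$$
\|P\dot\Phi\|\le C_0\|Q\dot v\|+C_\Lambda\eps\|P\dot v\|,\qquad
\|Q\dot\Phi\|\le\big(C_0\Lambda^{-1}+C_\Lambda\eps^2\big)\|\dot v\|,
$$
with $C_0\ge1$ independent of $\Lambda$.

Choose $\theta=1/(4C_0)$, then $\Lambda=8C_0/\theta$, and finally $\eps$ small. In the norm $\theta\|Pv\|+\|Qv\|$ the map $\Phi$ has Lipschitz constant at most $\frac12$ on the ball of radius $\theta\eta$. It maps this ball into itself because $\alpha=\eps\eta$. The fixed point satisfies $\|v\|\le C\alpha$.
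\end{proof}

\section{End of the proof of Theorem \ref{thm1}}\label{sec5}

We first show that the solution of Theorem \ref{exact} is smooth, including at the center. Extend $u,b,\nu$ evenly in $\rho$, and let $C^j$ stand for $C^j([-\ell,\ell],C^\infty(\RR/2\pi\mathbb Z))$. Since $\sigma\ge1$ and $u_\rho(\tau,0)=0$, we have $u\in C^1$ and $b,\nu\in C^0$.

Suppose that $u\in C^{j+1}$ and $b,\nu\in C^j$, and write $\bar f(\rho)=\int_0^1s^2f(s\rho)\,ds$. Then $E,H\in C^j$, and \eqref{grav} gives
$$
b_\rho=\rho E,\qquad d=\rho^2\bar H,\qquad d_\rho=\rho(H-\bar H).
$$
So $b,\nu\in C^{j+1}$ and $\rho^{-1}d\in C^j$. By \eqref{KG}, $\Delta u=A$ with an even function $A\in C^j$. Then $u_\rho=\rho\bar A$ and $u_{\rho\rho}=A-2\bar A$, so $u\in C^{j+2}$.

By induction, $u,b,\nu$ and $\bar H$ are smooth and even in $\rho$, and hence they define smooth functions on a ball in $\RR^3$. In Cartesian coordinates
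$$
g=-BN\,dt^2+|dx|^2+\eps^4n\bar H\,(x\cdot dx)^2,
$$
which is smooth. By Lemma \ref{bianchi} we have a solution of \eqref{EKG} for $r\le\ell/\eps$, and in particular for $r\le R$. It is even and periodic in $t$ by construction.

It remains to verify the estimates. Theorems \ref{approx} and \ref{exact} give
\begin{equation}\label{fine}
|\partial(\phi-\phi_{\rm app})|\le C\eps^4e^{-\eps r/2}+\frac{C\eps^2\alpha}{1+\eps r},\qquad \partial\in\{1,\partial_t,\partial_r\},
\end{equation}
which implies \eqref{est1} for small $\eps$. The bounds on $B$ and $N$ follow from \eqref{bnu} and \eqref{prof}. Finally,
$$
m=\frac{\eps}{2B}\int_0^{\eps r}s^2H\,ds,\qquad H=S^2+O(\eps^2w_0+\alpha^2w_1^2).
$$
Since $\alpha^2\ell$ is exponentially small, this proves \eqref{est2}. \hfill$\Box$

\section{Proof of Theorem \ref{thm2}}\label{sec6}

The solution of Theorem \ref{thm1} is even in $t$. So $\phi_t$ and the second fundamental form vanish on $\{t=0\}$. Let $\chi$ be a smooth cut-off function with $\chi=1$ on $[0,\frac12]$ and $\chi=0$ on $[1,\infty)$. We prescribe the scalar field $\phi_0(r)=\chi(r/R)\phi(0,r)$, zero time derivative, zero second fundamental form, and the spatial metric
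$$
(1-2m_0/r)^{-1}dr^2+r^2d\Omega^2 .
$$
The momentum constraint holds trivially. The Hamiltonian constraint is the linear equation
\begin{equation}\label{ham}
m_0'=r^2\Big(\tfrac12\big(1-2m_0/r\big)(\phi_0')^2+V(\phi_0)\Big),
\end{equation}
and $m(0,\cdot)$ solves it on $[0,R/2]$. We let $m_0$ be the continuation of this solution to $[0,\infty)$.

On $[R/2,R]$, estimate \eqref{fine} gives $|\phi_0|+|\phi_0'|\le C\alpha/r$. Hence
\begin{equation}\label{mass}
|m_0(r)-m(0,R/2)|\le C\alpha^2R\qquad(r\ge R/2),
\end{equation}
and the right-hand side is exponentially small. For $r\ge R$ the function $m_0$ equals a constant $M$, and $M=m_*\eps+O(\eps^3)$ by \eqref{est2}. Also $2|m_0|/r\le C\eps^2$ everywhere. The data are therefore smooth and complete, and they are Schwarzschild data for $r\ge R$.

Along causal curves of \eqref{metric} we have $|dr/dt|\le N<2$. Thus every inextendible causal curve in $\cD$ meets $\{t=0,\ r<R/2\}$ exactly once. So the periodic solution on $\cD$ is a globally hyperbolic development of the restriction of our data to this ball. We now use geometric uniqueness: every globally hyperbolic development of an open subset of the data embeds isometrically into the maximal development of the data, and the embedding preserves the scalar field. See \cite{CG69}, and \cite{Ri09} for scalar fields with a potential. This proves the claim on $\cD$.

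To locate the mass, note that \eqref{sys} and \eqref{fine} give
$$
|m_r|=r^2\Big|\frac{N}{2B}\big(N^{-2}\phi_t^2+\phi_r^2\big)+V(\phi)\Big|\le C\eps^4r^2e^{-\eps r}+C\alpha^2 .
$$
Hence $|m(t,r)-m(t,R/2)|\le C(e^{-1/(2\eps)}+\alpha^2R)$ for $\eps^{-2}\le r\le R/2$. By Lemma \ref{bianchi}, $|m_t(t,R/2)|\le C\alpha^2$. Since $m$ is periodic in $t$, it follows that $|m(t,R/2)-m(0,R/2)|\le C\alpha^2$ for all $t$. Together with \eqref{mass} this gives $|m(t,r)-M|\le e^{-c/\eps}$ for some $c>0$. \hfill$\Box$

\begin{thebibliography}{GGSZ25}

\bibitem[BW00]{BW00} P. Bizo\'n and A. Wasserman, On existence of mini-boson stars, \emph{Comm. Math. Phys.} 215 (2000), 357--373.

\bibitem[CG69]{CG69} Y. Choquet-Bruhat and R. Geroch, Global aspects of the Cauchy problem in general relativity, \emph{Comm. Math. Phys.} 14 (1969), 329--335.

\bibitem[CS17]{CS17} O. Chodosh and Y. Shlapentokh-Rothman, Time-periodic Einstein--Klein--Gordon bifurcations of Kerr, \emph{Comm. Math. Phys.} 356 (2017), 1155--1250.

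\bibitem[DPS23]{DPS23} T. Dohnal, D. E. Pelinovsky and G. Schneider, Traveling modulating pulse solutions with small tails for a nonlinear wave equation in periodic media, arXiv:2304.06214.

\bibitem[FFM10]{FFM10} G. Fodor, P. Forg\'acs and M. Mezei, Mass loss and longevity of gravitationally bound oscillating scalar lumps (oscillatons) in $D$-dimensions, \emph{Phys. Rev. D} 81 (2010), 064029.

\bibitem[Fo19]{Fo19} G. Fodor, A review on radiation of oscillons and oscillatons, arXiv:1911.03340.

\bibitem[GFF11]{GFF11} P. Grandcl\'ement, G. Fodor and P. Forg\'acs, Numerical simulation of oscillatons: extracting the radiating tail, \emph{Phys. Rev. D} 84 (2011), 065037.

\bibitem[GGSZ25]{GGSZ25} O. M. L. Gomide, M. Guardia, T. M. Seara and C. Zeng, On small breathers of nonlinear Klein--Gordon equations via exponentially small homoclinic splitting, \emph{Invent. Math.} (2025).

\bibitem[GS01]{GS01} M. D. Groves and G. Schneider, Modulating pulse solutions for a class of nonlinear wave equations, \emph{Comm. Math. Phys.} 219 (2001), 489--522.

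\bibitem[GS05]{GS05} M. D. Groves and G. Schneider, Modulating pulse solutions for quasilinear wave equations, \emph{J. Differential Equations} 219 (2005), 221--258.

\bibitem[GS08]{GS08} M. D. Groves and G. Schneider, Modulating pulse solutions to quadratic quasilinear wave equations over exponentially long length scales, \emph{Comm. Math. Phys.} 278 (2008), 567--625.

\bibitem[Ki08]{Ki08} S. Kichenassamy, Soliton stars in the breather limit, \emph{Class. Quantum Grav.} 25 (2008), 245004.

\bibitem[Le09]{Le09} E. Lenzmann, Uniqueness of ground states for pseudorelativistic Hartree equations, \emph{Anal. PDE} 2 (2009), 1--27; numbering as in arXiv:0801.3976.

\bibitem[Li77]{Li77} E. H. Lieb, Existence and uniqueness of the minimizing solution of Choquard's nonlinear equation, \emph{Stud. Appl. Math.} 57 (1977), 93--105.

\bibitem[LS21]{LS21} E. Lenzmann and J. Sok, A sharp rearrangement principle in Fourier space and symmetry results for PDEs with arbitrary order, \emph{Int. Math. Res. Not.} (2021).

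\bibitem[Ni72]{Ni72} L. Nirenberg, An abstract form of the nonlinear Cauchy--Kowalewski theorem, \emph{J. Differential Geom.} 6 (1972), 561--576.

\bibitem[Pa04]{Pa04} D. N. Page, Classical and quantum decay of oscillatons: oscillating self-gravitating real scalar field solitons, \emph{Phys. Rev. D} 70 (2004), 023002.

\bibitem[Ri09]{Ri09} H. Ringstr\"om, \emph{The Cauchy Problem in General Relativity}, European Mathematical Society, Z\"urich, 2009.

\bibitem[SS91]{SS91} E. Seidel and W.-M. Suen, Oscillating soliton stars, \emph{Phys. Rev. Lett.} 66 (1991), 1659--1662.

\bibitem[SS94]{SS94} E. Seidel and W.-M. Suen, Formation of solitonic stars through gravitational cooling, \emph{Phys. Rev. Lett.} 72 (1994), 2516--2519.

\bibitem[St10]{St10} D. Stuart, Existence and Newtonian limit of nonlinear bound states in the Einstein--Dirac system, \emph{J. Math. Phys.} 51 (2010), 032501.

\end{thebibliography}

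\end{document}
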